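\documentclass{amsart}

\usepackage{amssymb}
\usepackage{esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}

\numberwithin{equation}{section}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Poincar\'e inequalities, charts and $A_\infty$ weights]{Poincar\'e inequalities, charts and $A_\infty$ weights in metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a doubling measure on Euclidean space, or on a Carnot group, supports a Poincar\'e inequality if and only if it is a Muckenhoupt $A_\infty$ weight. This follows from a scale invariant form of Cheeger's absolute continuity conjecture, which we prove in every PI space. We then show that any two doubling measures supporting Poincar\'e inequalities on the same closed subset of Euclidean space are $A_\infty$ equivalent.
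\end{abstract}

\maketitle

\section{Basic Definitions}
Throughout, $(X,d)$ is a complete metric space with more than one point, balls are closed and measures are Borel regular. A measure $\mu$ is doubling if there is a $C$ with $0<\mu(B(x,2r))\leq C\mu(B(x,r))<\infty$ for all $x\in X$ and $r>0$. For $f\colon X\to\R$ we write $\Lip f(x)=\limsup_{y\to x}|f(y)-f(x)|/d(x,y)$. We start with the hypotheses of Cheeger's differentiation theorem \cite{Cheeger}.

\begin{definition}
A doubling measure $\mu$ on $X$ is \emph{admissible} if there are $1\leq p<\infty$ and $C,\Lambda\geq 1$ such that
\begin{equation}\label{eq:PI}
\fint_{B}|f-f_B|\,d\mu\leq Cr\Big(\fint_{\Lambda B}(\Lip f)^p\,d\mu\Big)^{1/p}
\end{equation}
for every ball $B$ of radius $r$ and every Lipschitz $f$, where $f_B$ is the mean of $f$ on $B$. We then call $(X,d,\mu)$ a PI space, and refer to $p,C,\Lambda$ and the doubling constant as the \emph{data} of $\mu$.
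\end{definition}

By \cite{Keith} one obtains the same class using upper gradients, or using gradients of smooth functions when $X=\R^n$. Thus a weight on $\R^n$ is admissible when it is $p$-admissible, in the sense of \cite{HKM}, for some $p$. A PI space is connected and, after increasing $p,C$ and $\Lambda$, satisfies
\begin{equation}\label{eq:morrey}
\sup_B f-\inf_B f\leq Cr\Big(\fint_{\Lambda B}(\Lip f)^p\,d\mu\Big)^{1/p};
\end{equation}
see Sections 4 and 5 of \cite{HK}.

\begin{definition}
For doubling measures $\mu$ and $\nu$ on $X$ we write $\mu\in A_\infty(\nu)$ if there are $C,\alpha>0$ such that
\begin{equation}\label{eq:Ainfty}
\frac{\mu(F)}{\mu(B)}\leq C\Big(\frac{\nu(F)}{\nu(B)}\Big)^{\alpha}
\end{equation}
for every ball $B$ and Borel $F\subset B$.
\end{definition}

When $\nu$ is Lebesgue measure these are the measures given by a Muckenhoupt $A_q$ weight for some $q<\infty$ \cite{CF}. They are admissible by the work of Fabes, Kenig and Serapioni \cite{FKS}. Bj\"orn, Buckley and Keith \cite{BBK} proved the converse on the real line.

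In higher dimensions the restrictions known to us come from differentiability. Bate and Speight \cite{BS} showed that a differentiable structure forces porous sets to be null and the measure to be pointwise doubling. Bate \cite{Bate} then decomposed the measure into measures on curve fragments. Combined with a theorem of De Philippis and Rindler \cite{DPR}, this gave the proof in \cite{DPMR} of Cheeger's conjecture that charts push the measure forward to an absolutely continuous one. In particular admissible measures on $\R^n$ are absolutely continuous, and the same holds in Carnot groups by \cite{DMMPR}. These conclusions are qualitative and place no restriction on, for example, a smooth weight. For related quantitative questions in which the measure is assumed to be Ahlfors regular see \cite{Azzam,Merlo}.

\begin{definition}
A \emph{Carnot group} $G$ is a simply connected nilpotent Lie group with a stratified Lie algebra. We fix an orthonormal basis of the first layer, which identifies it with some $\R^m$, and use the associated left invariant Carnot--Carath\'eodory distance. We write $0$ for the identity, $\delta_t$ for the dilations, $|E|$ for Haar measure and $\pi_G\colon G\to\R^m$ for the $1$-Lipschitz projection onto the first layer. The homogeneous dimension is the number $N$ with $|\delta_tE|=t^N|E|$.
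\end{definition}

A reader interested only in Euclidean spaces may take every group below to be Euclidean, in which case $\pi_G$ is the identity and $N$ is the dimension.

\begin{definition}\label{def:nondeg}
Let $G$ and $H$ be Carnot groups, $\varphi\colon X\to G$ be $1$-Lipschitz and $0<\lambda\leq 1$. We say $\varphi$ is \emph{$(H,\lambda)$-nondegenerate} at $x\in X$ and scale $r$ if there is a $1$-Lipschitz homomorphism $P\colon G\to H$, commuting with dilations, such that for each unit vector $\zeta$ in the first layer of $H$ some $y\in B(x,r)$ satisfies
\[|\zeta\cdot(\pi_HP\varphi(y)-\pi_HP\varphi(x))|\geq\lambda r.\]
\end{definition}

For $G=H=\R^n$ this is a single scale version of the condition that characterises uniqueness of derivatives with respect to a chart in \cite[Lemma 2.1]{BS}.

We will prove that, on the part of a PI space where $\varphi$ is nondegenerate at all scales, the measure of a set is bounded by a power of the size of its image (Theorem \ref{thm:main}). This is a quantitative form of Cheeger's conjecture, and the proof does not use the qualitative one. It follows that the admissible measures on a Carnot group, and in particular on $\R^n$, are exactly the $A_\infty$ weights (Theorem \ref{thm:carnot}). Even a Sobolev inequality for compactly supported functions, with no doubling assumption, forces $A_\infty$. Lastly we show that the admissible measures on an arbitrary closed subset of Euclidean space, if there are any, form a single $A_\infty$ class (Theorem \ref{thm:subsets}).

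\section{Vector fields on sets of small measure}
Fix a Carnot group $H$ of homogeneous dimension $N$, and let $X_1,\ldots,X_n$ be the left invariant vector fields given by the basis of its first layer. We write $\nabla f=(X_1f,\ldots,X_nf)$ and $\Div\Psi=\sum_jX_j\Psi_j$ for $\Psi\colon H\to\R^n$. Convolution is given by $\nu*k(x)=\int k(y^{-1}x)\,d\nu(y)$ and we put $k_t(x)=t^{-N}k(\delta_{1/t}x)$. Fix a smooth $h\geq0$ with integral one, supported in $B(0,1)$.

We use one fact from Calder\'on--Zygmund theory (see \cite[Chapter 6]{FS} and \cite[Chapters I and XIII]{Stein}). If $k\in C_c^\infty(H)$ has integral zero then, for all finite signed measures $S$, all $0<a<s$ and all $\beta>0$,
\begin{equation}\label{eq:weak}
\Big|\Big\{\Big|\int_a^sS*k_t\,\frac{dt}{t}\Big|>\beta\Big\}\Big|\leq\frac{C_k\|S\|}{\beta}.
\end{equation}

\begin{lemma}\label{lem:field}
There is an $L\geq1$, depending only on $H$, with the following property. If $E\subset H$ is compact, $r>0$ and $|E|\leq r^N$ then there is a smooth $\Psi\colon H\to\R^n$ with $|\Psi_j|\leq Lr$ and $|\nabla\Psi_j|\leq L$ for each $j$, and $\Div\Psi\geq1$ on $E$.
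\end{lemma}

\begin{remark}
In the plane, fields of this kind come from the covering theorem of Alberti, Cs\"ornyei and Preiss \cite{ACP}. In general the lemma is dual to a quantitative form of Allard's strong constancy lemma \cite{Allard}. The idea of combining a weak type estimate with positivity, used below, is that of \cite{Allard,DPR,DMMPR}. For quantitative results in the same spirit see \cite{BO,BW}.
\end{remark}

\begin{proof}
We first show that for each $\sigma>0$ there are $L_0,\varepsilon>0$ such that, for every compact $E\subset B(0,1)$ with $|E|\leq\varepsilon$, the convex set
\[\mathcal C=\{\Psi\in C_c^\infty(H;\R^n):|\Psi_j|\leq\sigma,\ |X_k\Psi_j|\leq L_0\text{ for all }j,k\}\]
contains a $\Psi$ with $\Div\Psi>1$ on $E$.

Suppose this fails for some $E$. Separating $\{\Div\Psi|_E:\Psi\in\mathcal C\}$ from the open convex set $\{v\in C(E):v>1\}$ gives a probability measure $\nu$ on $E$ with $\int\Div\Psi\,d\nu\leq1$ for all $\Psi\in\mathcal C$. By the Hahn--Banach and Riesz representation theorems there are signed measures $b_j,S_{jk}$ such that, as distributions,
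\[X_j\nu=b_j+\sum_kX_kS_{jk},\qquad\text{with}\qquad\sigma\sum_j\|b_j\|+L_0\sum_{j,k}\|S_{jk}\|\leq1.\]

Let $Y_j$ be the right invariant field agreeing with $X_j$ at $0$, so that $(X_jS)*k=S*(Y_jk)$. We have $t\,\partial_th_t=g_t$, where $g$ is the divergence, with respect to Haar measure, of $-h$ times the generator of the dilations. Expand this compactly supported field in a basis of right invariant fields. Each of these is divergence free and is a linear combination of products of the $Y_j$. Hence $g=\sum_jY_jg_j$ for some $g_j\in C_c^\infty(H)$. For $0<a<s\leq1$ we obtain
\[\nu*h_s-\nu*h_a=\sum_j\int_a^s(X_j\nu)*(g_j)_t\,dt=I+T,\]
where
\[I=\sum_j\int_a^sb_j*(g_j)_t\,dt\qquad\text{and}\qquad T=\sum_{j,k}\int_a^sS_{jk}*(Y_kg_j)_t\,\frac{dt}{t}.\]
Here $\|I\|_{L^1}\leq Cs/\sigma$ and, by \eqref{eq:weak}, $|\{|T|>\beta\}|\leq C/(L_0\beta)$.

Take $a$ so small that the support $U$ of $\nu*h_a$ has $|U|\leq2\varepsilon$, and let $\beta=1/(4|B(0,2)|)$. The function $\nu*h_s$ has integral one, is supported in $B(0,2)$ and is bounded by $Cs^{-N}$. Outside $U\cup\{|T|>\beta\}$ it is at most $|I|+\beta$. Therefore
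\[1\leq Cs^{-N}\Big(2\varepsilon+\frac{C}{L_0\beta}\Big)+\frac{Cs}{\sigma}+\frac14,\]
with $C$ depending only on $H$. This is false if we choose $s$ small, and then $\varepsilon$ small and $L_0$ large.

Now take a locally finite smooth partition of unity $\chi_i$, with $\chi_i$ supported in a unit ball $B_i$ and $\sum_i|X_k\chi_i|\leq C_0$ for each $k$. Let $L_0$ and $\varepsilon$ correspond to $\sigma=1/(2nC_0)$. If $E\subset H$ is compact and $|E|\leq\varepsilon$, left translation gives a field $\Psi^i$ as above for each $E\cap B_i$. The field $\Psi=2\sum_i\chi_i\Psi^i$ satisfies $|\Psi_j|\leq2\sigma$, $|X_k\Psi_j|\leq2L_0+2C_0\sigma$ and, on $E$, $\Div\Psi\geq2-2nC_0\sigma=1$. The lemma follows by dilating.
\end{proof}

We will need to make such a field nearly linear at a prescribed scale.

\begin{lemma}\label{lem:smooth}
Given $L,\tau>0$ there is a $\kappa>0$ with the following property. Suppose $\Psi\colon H\to\R^n$ is smooth, $|\nabla\Psi_j|\leq L$ for each $j$, and $\Div\Psi\geq1$ on $B(y,2r)$. Then there is a smooth $\Psi'$ with $|\nabla\Psi'_j|\leq L$ on $H$ such that, on $B(y,r)$,
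\[\Div\Psi'\geq1,\qquad|\Psi'_j-\Psi_j|\leq\tau r,\qquad|\nabla\Psi'_j(z)-\nabla\Psi'_j(z')|\leq\tau\quad\text{if }d(z,z')\leq\kappa r.\]
\end{lemma}

\begin{proof}
We may suppose $y=0$ and $r=1$. For $0<t\leq1$ let $\Psi'(z)=\int h_t(q)\Psi(q^{-1}z)\,dq$. This operation commutes with the $X_k$, which gives the bounds on $\nabla\Psi'_j$ and $\Div\Psi'$. Since $\Psi_j$ is $L$-Lipschitz, and $d(q^{-1}z,z)\to0$ as $q\to0$ uniformly for $z\in B(0,1)$, the second estimate holds for some $t$ depending only on $L$, $\tau$ and $H$. Finally $\nabla\Psi'_j(z)=\int h_t(zq^{-1})\nabla\Psi_j(q)\,dq$ has a modulus of continuity on $B(0,1)$ depending only on $t$, $L$ and $H$.
\end{proof}

\section{Energies of cubes}
In this section $(X,d,\mu)$ is a PI space, $p$ and $\Lambda$ are as in \eqref{eq:PI}, and $u\colon X\to\R^m$ is $1$-Lipschitz. Constants may depend on $m$ and the data.

By Christ \cite[Theorem 11]{Christ} there are $a,b\in(0,1)$, $\ell_0,\eta,C>0$ and, for each $k\in\mathbb Z$, a family of disjoint open sets covering almost all of $X$ with the following properties. The sets are called cubes of generation $k$, and for such a cube we write $\ell(Q)=\ell_0b^k$.
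\begin{enumerate}
\item Each cube lies in exactly one cube of the previous generation, its parent.
\item We have $\diam Q\leq\ell(Q)$ and $B(z_Q,a\ell(Q))\subset Q$ for some point $z_Q$.
\item The set $\partial_tQ=\{x\in Q:d(x,X\setminus Q)\leq t\ell(Q)\}$ has $\mu(\partial_tQ)\leq Ct^\eta\mu(Q)$ for all $t>0$.
\end{enumerate}
A subcube of $Q$ means $Q$ or one of its descendants. The set not covered by a given generation is porous, by (1) and (2), and so is null for every doubling measure. We use the cutoff functions
\[\chi_{Q,t}(x)=\min\{1,\ d(x,X\setminus Q)/(t\ell(Q))\}.\]
Note that if $f$ is $L$-Lipschitz and $|f|\leq t\ell(Q)$ on $Q$ then $\chi_{Q,t}f$ is $(L+1)$-Lipschitz.

\begin{definition}
For a cube $Q$ and $\xi\in\R^m$ let
\[e_Q(\xi)=\inf_\psi\fint_Q\big(\Lip(\xi\cdot u+\psi)\big)^p+\Big|\frac{\psi}{\ell(Q)}\Big|^p\,d\mu,\]
where the infimum is over Lipschitz $\psi\colon X\to\R$ vanishing outside $Q$. Let $\|\cdot\|$ be the $L^2$ norm for normalised Lebesgue measure on the unit ball of $\R^m$ and define
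\[W(Q)=(2-\|e_Q\|^2)\,\mu(Q).\]
\end{definition}

The function $e_Q^{1/p}$ is a seminorm and $e_Q(\xi)\leq|\xi|^p$. Hence $\mu(Q)\leq W(Q)\leq2\mu(Q)$. These energies are modelled on the subadditive cell energies of Dal Maso and Modica \cite{DM}. The next lemma is the only use of \eqref{eq:PI} in the proof of Theorem \ref{thm:main}.

\begin{lemma}\label{lem:lower}
Given $\lambda,\tau\in(0,1]$ there is a $c>0$ with the following property. Suppose $|\xi|\leq1$, $d(x,y)\leq r$ and $|\xi\cdot(u(y)-u(x))|\geq\lambda r$. Then any generation whose cubes satisfy $\tau\ell(Q)\leq r\leq\ell(Q)$ contains a cube $Q$ meeting $B(x,2\Lambda r)$ with $e_Q(\xi)\geq c$.
\end{lemma}

\begin{proof}
Let $f=\xi\cdot u$ and $B=B(x,2r)$. Since $f$ is $1$-Lipschitz, $|f-f_B|\geq\lambda r/4$ on one of $B(x,\lambda r/4)$ and $B(y,\lambda r/4)$. By doubling, $\fint_B|f-f_B|\,d\mu\geq c'r$ for some $c'>0$.

Suppose $e_Q(\xi)<c$ for each of the finitely many cubes of the generation that meet $\Lambda B$, and let $\psi$ be the sum of functions witnessing this. These cubes have total measure at most $C\mu(B)$. Applying \eqref{eq:PI} to $f+\psi$,
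\[c'r\leq\fint_B|f+\psi-(f+\psi)_B|\,d\mu+2\fint_B|\psi|\,d\mu\leq Cc^{1/p}r,\]
which is impossible for small $c$.
\end{proof}

For finitely many disjoint subcubes $Q_1,Q_2,\ldots$ of $Q$ we will write
\[\omega_i=\frac{\mu(Q_i)}{\mu(Q)},\qquad\omega_0=1-\sum_{i\geq1}\omega_i,\qquad\Delta=\frac{W(Q)-\sum_{i\geq1}W(Q_i)}{\mu(Q)},\]
and call $\Delta$ the \emph{defect} of the family.

\begin{lemma}\label{lem:defect}
We have $\Delta\geq\omega_0+\sum_{i\geq1}\omega_i\|e_{Q_i}-e_Q\|^2$.
\end{lemma}

\begin{proof}
Write $e_i=e_{Q_i}$, $e_0(\xi)=|\xi|^p$ and $\bar e=\sum_{i\geq0}\omega_ie_i$. A sum of competitors for the $Q_i$ is a competitor for $Q$. It vanishes near almost every point of $Q\setminus\bigcup_iQ_i$, since that set is, up to a null set, a union of cubes. Thus $0\leq e_Q\leq\bar e$, and so $\|\bar e-e_Q\|^2\leq\|\bar e\|^2-\|e_Q\|^2$. It follows that
\[\sum_{i\geq0}\omega_i\|e_i-e_Q\|^2=\sum_{i\geq0}\omega_i\|e_i\|^2-\|\bar e\|^2+\|\bar e-e_Q\|^2\leq\sum_{i\geq0}\omega_i\|e_i\|^2-\|e_Q\|^2.\]
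The right hand side equals $\Delta-\omega_0(2-\|e_0\|^2)$, which is at most $\Delta-\omega_0$.
\end{proof}

If the defect is small then a function of small amplitude cannot have a large average gradient in any direction that the energy sees.

\begin{lemma}\label{lem:variation}
Given $L\geq1$ and $\gamma>0$ there is a $\sigma\in(0,1/2)$ with the following property. Suppose the subcubes $Q_i$ of $Q$ have defect at most $\sigma$. Let $g$ be $L$-Lipschitz, vanish outside $Q$ and satisfy $|g|\leq\sigma\ell(Q)$. If $w_i\in\R^m$ satisfy $|w_i|\leq L$ and
\begin{equation}\label{eq:linear}
\sum_{i\geq1}\int_{Q_i}\Lip(g-w_i\cdot u)\,d\mu\leq\sigma\mu(Q),
\end{equation}
then $w=\sum_{i\geq1}\omega_iw_i$ satisfies $e_Q(w)\leq\gamma$.
\end{lemma}

\begin{proof}
Here sums are over $i\geq1$ and $C$ may depend on $L$ and $\gamma$. Let $|\xi|\leq2L$ and $0<t<1$. Take nearly optimal functions $\psi_i$ for $e_{Q_i}(\xi+tw_i)$ and use $\psi=tg+\sum\psi_i$ as a competitor for $e_Q(\xi)$. On $Q_i$ we have
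\begin{gather*}
\Lip(\xi\cdot u+\psi)\leq\Lip((\xi+tw_i)\cdot u+\psi_i)+\Lip(g-w_i\cdot u),\\
|\psi|/\ell(Q)\leq|\psi_i|/\ell(Q_i)+\sigma.
\end{gather*}
Almost everywhere else in $Q$ the left hand sides are at most $3L$ and $\sigma$. Now $\Lip(g-w_i\cdot u)\leq2L$, and $\omega_0\leq\sigma$ by Lemma \ref{lem:defect}. So \eqref{eq:linear} and Minkowski's inequality give
\begin{equation}\label{eq:twoscale}
e_Q(\xi)\leq\sum\omega_ie_{Q_i}(\xi+tw_i)+C\sigma^{1/p}.
\end{equation}

As $e_Q$ need not be differentiable, we mollify in $\xi$. Let $\rho$ be a smooth even probability density supported where $|\xi|^p\leq\min(1,\gamma/2)$, and put $\tilde e=e_Q*\rho$. This function is convex, $\tilde e\geq e_Q$, $\tilde e(0)\leq\gamma/2$, and its second derivatives on $B(0,2L)$ are at most $C$. By homogeneity, $|e_{Q_i}*\rho-\tilde e|\leq C\|e_{Q_i}-e_Q\|$ on $B(0,2L)$, and $\sum\omega_i\|e_{Q_i}-e_Q\|\leq\sigma^{1/2}$ by Lemma \ref{lem:defect}. Writing $\sigma'=\sigma^{1/p}+\sigma^{1/2}$ and averaging \eqref{eq:twoscale} around $\xi=-w$, we find
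\[\tilde e(-w)\leq\sum\omega_i\tilde e(-w+tw_i)+C\sigma'\leq\tilde e(-w)+t\nabla\tilde e(-w)\cdot w+Ct^2+C\sigma'.\]
By convexity $\nabla\tilde e(-w)\cdot w\leq\tilde e(0)-\tilde e(-w)\leq\gamma/2-e_Q(w)$. Hence
\[e_Q(w)\leq\gamma/2+Ct+C\sigma'/t,\]
and we choose $t$ and then $\sigma$ small.
\end{proof}

\section{Quantitative absolute continuity}

\begin{theorem}\label{thm:main}
Let $(X,d,\mu)$ be a PI space, $G$ and $H$ be Carnot groups, $N$ be the homogeneous dimension of $H$ and $0<\lambda\leq1$. There are $C,\alpha>0$, depending only on $G$, $H$, $\lambda$ and the data, for which the following holds.

Let $\varphi\colon X\to G$ be $1$-Lipschitz, $F\subset B(x_0,R)$, and $B(y_i,r_i)$ be countably many balls in $G$. Suppose that for each $x\in F$ there is an $i$ such that $\varphi(x)\in B(y_i,r_i)$ and $\varphi$ is $(H,\lambda)$-nondegenerate at $x$ at every scale $r$ with $r_i\leq r\leq R$. Then
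\[\mu(F)\leq C\Big(\frac{\sum_ir_i^N}{R^N}\Big)^{\alpha}\mu(B(x_0,R)).\]
\end{theorem}

The idea is to follow $F$ down through the scales, pausing whenever the density of the covering balls has grown by a large factor. The cubes at which we pause have a small image, so Lemma \ref{lem:field} supplies functions of small amplitude and large average gradient. By Lemma \ref{lem:variation} each pause must then reduce $W$ by a definite proportion.

\begin{proof}
By continuity of $\mu$ along increasing unions we may suppose there are finitely many balls. After discarding a null set, each point of $F$ lies in a cube of every generation. The ball $B(x_0,R)$ meets boundedly many cubes with $bR<\ell(Q)\leq R$, each of measure at most $C\mu(B(x_0,R))$. So we may suppose that $F$ is contained in one such cube $Q_0$. We use the energies defined by $u=\pi_G\varphi$, and let $n$ be the dimension of the first layer of $H$.

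We fix constants in the following order.
\begin{itemize}
\item Take $\tau_0\in(0,1)$ such that $\mu(\partial_{2\tau_0}Q)<\mu(Q)/2$ for all cubes.
\item Let $c$ be given by Lemma \ref{lem:lower} for $\lambda$ and $\tau_0/(2\Lambda)$, and $L$ by Lemma \ref{lem:field}.
\item Let $\sigma$ be given by Lemma \ref{lem:variation} for $8L$ and $\gamma=c(4n)^{-p}$.
\item Take $\tau\in(0,\sigma/2)$ such that $\mu(\partial_\tau Q)\leq\sigma\mu(Q)/(36L)$ for all cubes.
\item Let $\kappa$ be given by Lemma \ref{lem:smooth} for $L$ and $\tau$, and take $k\in\mathbb N$ with $b^k\leq\kappa$.
\item Let $K>1$ be large in terms of all of these, and put $M=b^{-N(k+1)}K$.
\end{itemize}

For $A\subset G$ let $\mathfrak m(A)$ be the sum of $r_i^N$ over those $i$ with $y_i\in A$. For a cube $Q$ define
\[\widehat Q=\{y\in G:d(y,\varphi(Q))\leq\ell(Q)\},\qquad\theta(Q)=\mathfrak m(\widehat Q)/\ell(Q)^N.\]
If $Q'$ is a child of $Q$ then $\widehat{Q'}\subset\widehat Q$, so $\theta(Q')\leq b^{-N}\theta(Q)$. Call a subcube $Q$ of $Q_0$ \emph{$t$-light} if it meets $F$ and $\theta\leq t$ on $Q$ and on all its ancestors up to $Q_0$. Then $Q_0$ is $\theta_0$-light for $\theta_0=\ell(Q_0)^{-N}\sum_ir_i^N$. We may suppose $F\neq\varnothing$ and $\theta_0\leq b^N$, since otherwise the theorem is trivial.

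Let $Q$ be $t$-light, where $Kt\leq b^N$. If $x\in F\cap Q$ has index $i$, the cube $Q_x\ni x$ with $r_i\leq\ell(Q_x)<r_i/b$ is a subcube of $Q_0$ and has $\theta(Q_x)>b^N\geq Kt$. So it is a proper descendant of $Q$. In particular $y_i\in\widehat Q$, and therefore
\begin{equation}\label{eq:ri}
r_i\leq t^{1/N}\ell(Q)\leq K^{-1/N}\ell(Q).
\end{equation}
Let $\mathcal S$ be the family of maximal subcubes $T$ of $Q$ that meet $F$ and have $\theta(T)>Kt$. It covers $F\cap Q$, and it is finite because each member contains some $Q_x$. The \emph{successors} $Q_1,Q_2,\ldots$ of $Q$ are the cubes that meet $F$ and lie $k$ generations below a member of $\mathcal S$. They are disjoint, cover $F\cap Q$ and are $Mt$-light.

\begin{claim}\label{cl:small}
Each $T\in\mathcal S$ has $\ell(T)\leq K^{-1/N}\ell(Q)$. For any $1$-Lipschitz $P\colon G\to H$, the set $E=\bigcup_{T\in\mathcal S}B(P\varphi(z_T),2\ell(T))$ has $|E|\leq C\ell(Q)^N/K$.
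\end{claim}

\begin{proof}
If $\mathcal S'\subset\mathcal S$ and the sets $\widehat T$, $T\in\mathcal S'$, are disjoint then
\[\sum_{T\in\mathcal S'}\ell(T)^N\leq\frac{\mathfrak m(\widehat Q)}{Kt}\leq\frac{\ell(Q)^N}{K}.\]
Taking a single cube proves the first assertion. For the second, select from the balls $B(\varphi(z_T),2\ell(T))\supset\widehat T$ a disjoint subfamily such that every ball meets a selected ball which is at least as large. Then $E$ is covered by the balls $B(P\varphi(z_T),6\ell(T))$ with $T$ selected.
\end{proof}

\begin{claim}\label{cl:defect}
The successors of $Q$ have defect greater than $\sigma$.
\end{claim}

\begin{proof}
Suppose not, so that $\omega_0\leq\sigma<1/2$. For large $K$ every successor has diameter at most $\tau_0\ell(Q)$. The successors cannot all lie in $\partial_{2\tau_0}Q$, so there is an $x\in F\cap Q\setminus\partial_{\tau_0}Q$. Let $r=\tau_0\ell(Q)/(2\Lambda)$, so that $B(x,2\Lambda r)\subset Q$. By \eqref{eq:ri}, for large $K$ the map $\varphi$ is nondegenerate at $x$ and scale $r$. Let $P$ be the homomorphism given by Definition \ref{def:nondeg}. Then $\pi_HP=P_1\pi_G$ for a linear map $P_1$ of norm at most one, and Lemma \ref{lem:lower} gives
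\begin{equation}\label{eq:coercive}
e_Q(P_1^{\top}\zeta)\geq c|\zeta|^p\qquad\text{for all }\zeta\in\R^n.
\end{equation}

Write $\phi=P\varphi$. Let $\Psi$ be given by Lemma \ref{lem:field} for the set $E$ of Claim \ref{cl:small}, so that $|\Psi_j|\leq CK^{-1/N}\ell(Q)$. For each $T\in\mathcal S$ let $\Psi^T$ be obtained from $\Psi$ by applying Lemma \ref{lem:smooth} in the ball $B(\phi(z_T),\ell(T))$, which contains $\phi(T)$. For $1\leq j\leq n$ define
\[f_j=\Psi_j\circ\phi+\sum_{T\in\mathcal S}\chi_{T,\tau}\,(\Psi_j^T-\Psi_j)\circ\phi,\qquad g_j=\chi_{Q,\tau}f_j.\]
The terms of the sum are $(2L+1)$-Lipschitz and are nonzero on disjoint sets, so $f_j$ is $(5L+2)$-Lipschitz. For large $K$ we have $|f_j|\leq\tau\ell(Q)$. Thus $g_j$ is $8L$-Lipschitz, vanishes outside $Q$ and satisfies $|g_j|\leq\sigma\ell(Q)$.

For a successor $Q_i$ below $T\in\mathcal S$ put
\[\zeta_{ij}=\nabla\Psi_j^T(\phi(z_{Q_i})),\qquad w_{ij}=P_1^{\top}\zeta_{ij}.\]
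A smooth function $v$ on $H$ satisfies $v(z')-v(z)=\nabla v(z)\cdot(\pi_Hz'-\pi_Hz)+o(d(z,z'))$ as $z'\to z$. Near any $y\in Q_i\setminus(\partial_\tau T\cup\partial_\tau Q)$ we have $g_j=\Psi_j^T\circ\phi$. Since $w_{ij}\cdot u=\zeta_{ij}\cdot\pi_H\phi$ and $\diam Q_i\leq\kappa\ell(T)$, it follows that
\[\Lip(g_j-w_{ij}\cdot u)(y)\leq|\nabla\Psi_j^T(\phi(y))-\zeta_{ij}|\leq\tau.\]
The excluded boundary layers have total measure at most $\sigma\mu(Q)/(18L)$, and on them the left hand side is at most $9L$. Hence \eqref{eq:linear} holds for $g_j$ and the vectors $w_{ij}$.

By Lemma \ref{lem:variation} and \eqref{eq:coercive}, the vector $\zeta_j=\sum_{i\geq1}\omega_i\zeta_{ij}$ satisfies $|\zeta_j|\leq1/(4n)$. So the matrix with rows $\zeta_1,\ldots,\zeta_n$ has trace at most $1/4$. However, the matrix with rows $\zeta_{i1},\ldots,\zeta_{in}$ has trace $\Div\Psi^T(\phi(z_{Q_i}))\geq1$, so the former trace is at least $1-\omega_0>1/2$. This is a contradiction.
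\end{proof}

As $W(Q)\leq2\mu(Q)$, Claim \ref{cl:defect} gives $\sum_iW(Q_i)\leq(1-\sigma/2)W(Q)$. Let $J$ be the largest integer with $M^J\theta_0\leq b^N$. Starting from $Q_0$ we may pass to successors $J$ times, and the resulting cubes cover $F$. Therefore
\[\mu(F)\leq2(1-\sigma/2)^J\mu(Q_0)\leq C\theta_0^{\alpha}\mu(Q_0),\]
where $\alpha$ is defined by $M^{-\alpha}=1-\sigma/2$.
\end{proof}

Writing $\mathcal H^N_\infty$ for Hausdorff content and taking the infimum over covers, we obtain the following.

\begin{corollary}\label{cor:content}
In the setting of Theorem \ref{thm:main}, if $\varphi$ is $(H,\lambda)$-nondegenerate at every point of $F\subset B(x_0,R)$ and every scale $r\leq R$, then
\[\mu(F)\leq C\big(\mathcal H^N_\infty(\varphi(F))/R^N\big)^\alpha\mu(B(x_0,R)).\]
When $G=H$ we may replace $\mathcal H^N_\infty(\varphi(F))$ by $|\varphi(F)|$.
\end{corollary}

\begin{remark}
Let $(U,\varphi)$ be an $n$-dimensional chart in a PI space, scaled so that $\varphi$ is $1$-Lipschitz. The upper and lower pointwise Lipschitz constants of a Lipschitz function agree almost everywhere \cite{Cheeger}. Applying this to $\zeta\cdot\varphi$ for a countable dense set of $\zeta$, and using \cite[Lemma 2.1]{BS}, we see that at almost every point of $U$ the map $\varphi$ is $(\R^n,\lambda)$-nondegenerate at all scales below $R$, for some rational $\lambda,R>0$. Thus Corollary \ref{cor:content} contains the theorem of \cite{DPMR} for PI spaces. It shows further that, on each such piece of a ball of radius $R$, the image measure has a density in $L^{1+\varepsilon}$. Here $\varepsilon$ and the normalised norm of the density are controlled by $n$, $\lambda$ and the data.
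\end{remark}

\section{Admissible measures on Carnot groups}

\begin{theorem}\label{thm:carnot}
Let $G$ be $\R^n$ or any other Carnot group, and let $\mu$ give finite positive measure to each ball in $G$. The following are equivalent.
\begin{enumerate}
\item The measure $\mu$ is admissible.
\item There are $1\leq p<q<\infty$ and $C$ such that
\[\Big(\fint_B|f|^q\,d\mu\Big)^{1/q}\leq Cr\Big(\fint_B(\Lip f)^p\,d\mu\Big)^{1/p}\]
whenever $B$ is a ball of radius $r$ and $f$ is Lipschitz and vanishes outside $B$.
\item The measure $\mu$ is doubling and is $A_\infty$ with respect to Haar measure.
\end{enumerate}
The constants in each condition depend only on $G$ and on those in any other.
\end{theorem}

\begin{remark}
The new content is that (1) and (2) imply (3). That a Sobolev inequality implies doubling is due to Korobenko, Maldonado and Rios \cite{KMR}, and passing from it to a Poincar\'e inequality with large exponent is an idea of Coulhon \cite{Coulhon}.
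\end{remark}

We first record two standard facts about $A_\infty$, following \cite{CF}. The first is stated in a form that will be needed again in the next section.

\begin{lemma}\label{lem:iterate}
Let $R$ be a cube and $\mathcal F$ be a family of subcubes of $R$ which contains the parent of each of its members other than $R$. Let $\nu$ be doubling, $\mathfrak m$ be a finite measure on $R$ and $0<\beta<1$. Suppose that for each $Q\in\mathcal F$ and each union $\Omega$ of members of $\mathcal F$,
\[\nu(\Omega\cap Q)\leq\beta\nu(Q)\quad\text{implies}\quad\mathfrak m(\Omega\cap Q)\leq(1-\beta)\mathfrak m(Q).\]
Then $\mathfrak m(\Omega)\leq C(\nu(\Omega)/\nu(R))^\alpha\mathfrak m(R)$ for all such $\Omega$, where $C,\alpha>0$ depend only on $\beta$, the doubling constant of $\nu$ and the constants of the cubes.
\end{lemma}

\begin{proof}
Let $D$ bound the ratio of the $\nu$ measure of a cube to that of a child. Let $\Omega^*$ be the union of those $Q\in\mathcal F$ with $\nu(\Omega\cap Q)>\beta\nu(Q)/D$. Then $\Omega\subset\Omega^*$ and $\nu(\Omega^*)\leq D\nu(\Omega)/\beta$. If $\nu(\Omega)\leq\beta\nu(R)/D$ then, by considering its parent, each maximal such $Q$ has $\nu(\Omega\cap Q)\leq\beta\nu(Q)$. Hence $\mathfrak m(\Omega)\leq(1-\beta)\mathfrak m(\Omega^*)$. This may be iterated $J$ times provided $(D/\beta)^J\nu(\Omega)\leq\nu(R)$.
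\end{proof}

For a doubling measure, an open set is a union of cubes up to a null set, and a ball is almost covered by boundedly many cubes of comparable size. So, by outer regularity, a doubling measure $\mu$ is in $A_\infty(\nu)$ as soon as $\mathfrak m=\mu$ satisfies the implication in Lemma \ref{lem:iterate} for all cubes with $\ell(Q)\leq\diam X$. Conversely, if $\mu\in A_\infty(\nu)$ then a set carrying half the $\mu$ measure of a cube carries a definite proportion of its $\nu$ measure. Taking complements and exchanging the roles of the measures gives $\nu\in A_\infty(\mu)$. Thus $A_\infty$ is an equivalence relation.

\begin{lemma}\label{lem:transfer}
If $\nu$ is admissible and $\mu\in A_\infty(\nu)$ then $\mu$ is admissible.
\end{lemma}

\begin{proof}
Let $\alpha$ be an exponent for $\nu\in A_\infty(\mu)$, let $p$ be as in \eqref{eq:morrey} for $\nu$ and put $q=2p/\min(\alpha,1)$. If $g\geq0$ and $\fint_Bg^q\,d\mu\leq1$ then Chebyshev's inequality gives $\nu(B\cap\{g>t\})\leq Ct^{-2p}\nu(B)$ for $t\geq1$, and so $\fint_Bg^p\,d\nu\leq C$. By homogeneity, \eqref{eq:morrey} holds for $\mu$ with exponent $q$.
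\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:carnot}]
The identity map of $G$ is $(G,1)$-nondegenerate at every point and scale, as we see by taking $P$ to be the identity and $y=x\exp(r\zeta)$. So (1) implies (3) by Corollary \ref{cor:content}. Haar measure is admissible \cite{Jerison}, so (3) implies (1) by Lemma \ref{lem:transfer}. Applying \eqref{eq:morrey} in $2B$ shows that (1) implies (2).

Assume (2) and fix $s$ with $1/p-1/s>1/q$. Let $f$ be Lipschitz and vanish outside $B$, with $\fint_B(\Lip f)^s\,d\mu\leq1$, and write $v(t)=\mu(\{|f|\geq t\})/\mu(B)$. Applying (2) to $(|f|-t)_+$ and using H\"older's inequality,
\[(t'-t)\,v(t')^{1/q}\leq Cr\,v(t)^{1/p-1/s}\qquad\text{for }0<t<t'.\]
Since $q(1/p-1/s)>1$, De Giorgi's iteration along $t_j=C'r(1-2^{-j})$ gives $v(C'r)=0$ for a large constant $C'$. Thus, for all Lipschitz $f$ vanishing outside $B$,
\begin{equation}\label{eq:sup}
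\sup|f|\leq Cr\Big(\fint_B(\Lip f)^s\,d\mu\Big)^{1/s}.
\end{equation}
Using this in $B(x,2r)$ for $f=(r-d(x,\cdot))_+$ shows that $\mu$ is doubling.

Now let $f$ be any Lipschitz function, $B$ have radius $r$ and $A^s>\fint_{2B}(\Lip f)^s\,d\mu$. Suppose $z_1,\ldots,z_k\in B$ and the values $f(z_i)$ are pairwise more than $2Ar$ apart. The function
\[f_i=\min\{Ar-|f-f(z_i)|,\ Ar-Ad(\cdot,z_i)\}_+\]
vanishes outside $2B$ and equals $Ar$ at $z_i$. Moreover $\Lip f_i\leq\max(\Lip f,A)$, and $\Lip f_i$ vanishes outside $\{|f-f(z_i)|\leq Ar\}$. These sets are disjoint, so summing the $s$th power of \eqref{eq:sup} over $i$ gives $kA^s\leq CA^s$. Since $B$ is connected, $f(B)$ is an interval, and we have shown that its length is at most $CAr$. This proves (1).
\end{proof}

\begin{remark}
For a smooth positive weight $w$ on $\R^n$, the scale invariant parabolic Harnack inequality for $w^{-1}\Div(w\nabla\,\cdot\,)$ is equivalent to doubling together with a Poincar\'e inequality of exponent two \cite{Grigoryan,Saloff}. By Theorem \ref{thm:carnot} it can hold only if $w$ is an $A_\infty$ weight, with constants depending only on $n$ and the Harnack constant.
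\end{remark}

\section{Admissible measures on subsets of Euclidean space}

\begin{theorem}\label{thm:subsets}
Let $X\subset\R^D$ be closed and carry the Euclidean distance, and let $\mu$ be admissible on $X$. Then a doubling measure $\nu$ on $X$ is admissible if and only if $\mu\in A_\infty(\nu)$. In that case the constants in \eqref{eq:Ainfty} depend only on $D$ and the data of $\mu$ and $\nu$.
\end{theorem}

No regularity of $X$ is assumed, and its dimension may vary from place to place. One direction is Lemma \ref{lem:transfer}, so we fix admissible measures $\mu$ and $\nu$. We use the cubes and energies of $\mu$, with $u\colon X\to\R^D$ the inclusion. To prove the theorem we sort the cubes into trees on which $X$ resembles a Lipschitz graph, as in the corona decompositions of David and Semmes \cite{DS}, and compare both measures with $n$-dimensional content on each tree.

\begin{definition}
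Let $V\subset\R^D$ be a subspace and $\lambda>0$. A cube $Q$ is \emph{$(V,\lambda)$-flat} if for every $x\in Q$:
\begin{enumerate}
\item for each unit $\xi\in V$ there is a $y\in Q$ with $|\xi\cdot(y-x)|\geq\lambda\ell(Q)$;
\item for each unit $\xi\in V^\perp$ and $y\in X\cap B(x,\ell(Q))$ we have $|\xi\cdot(y-x)|<ab\,\ell(Q)/2$.
\end{enumerate}
\end{definition}

If $\ell(Q)\leq\diam X$ then (2) forces $V\neq\{0\}$, since $X$ is connected.

\begin{lemma}\label{lem:corona}
There are $\lambda\in(0,1)$ and $C_1$ such that the subcubes of any cube $Q_0$ can be divided into good and bad cubes as follows. The cube $Q_0$ is bad and
\[\sum_{Q\text{ bad}}\mu(Q)\leq C_1\mu(Q_0).\]
Each good cube $Q$ is $(V_Q,\lambda)$-flat for some $V_Q$, and $V_Q=V_{Q'}$ whenever $Q$ and its parent $Q'$ are both good.
\end{lemma}

\begin{proof}
Let $c$ be given by Lemma \ref{lem:lower} for $ab/2$ and $1$. Take $\gamma>0$ with $2\gamma^p<c$ and put $\gamma'=(\gamma/\sqrt D)^p/2$. The functions $e_Q$ are $p$-Lipschitz on the unit ball. So there is an $\varepsilon>0$ such that $\|e_Q-e_R\|\leq\varepsilon$ implies $|e_Q-e_R|\leq\gamma'$ on the unit ball.

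Declare $Q_0$ to be a root and, given a root $R$, declare the maximal subcubes $Q$ of $R$ with $\|e_Q-e_R\|>\varepsilon$ to be roots. By Lemma \ref{lem:defect}, applied to finite subfamilies, these cubes satisfy $\varepsilon^2\sum\mu(Q)\leq W(R)-\sum W(Q)$. Telescoping gives
\begin{equation}\label{eq:roots}
\sum_{R\text{ root}}\mu(R)\leq(1+2\varepsilon^{-2})\mu(Q_0).
\end{equation}
Let $R(Q)$ be the smallest root of which $Q$ is a subcube. Call $Q$ good if it is not a root and every cube $Q'$ of the same generation with $d(Q,Q')\leq2\Lambda\ell(Q)$ is a subcube of $Q_0$ with $R(Q')=R(Q)$.

Suppose $Q$ is bad but not a root, and let $Q'$ witness this. Then either $Q'$ is disjoint from $R(Q)$, or $Q'$ is a subcube of $Q_0$ and $Q$ is disjoint from $R(Q')$. So one of the two cubes, say $Q''$, lies within $2\Lambda\ell(Q'')$ of the complement of $R(Q'')$. Each $Q''$ arises from boundedly many $Q$, all of comparable measure. By property (3) of the cubes, those $Q''$ with a given root $R$ and lying $j$ generations below it have total measure at most $Cb^{j\eta}\mu(R)$. Summing over $j$ and using \eqref{eq:roots} gives the bound for bad cubes.

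For each root $R$, John's theorem provides a quadratic form $q$ with $q^{1/2}\leq e_R^{1/p}\leq(Dq)^{1/2}$. Let $V$ be spanned by its eigenvectors with eigenvalue at least $\gamma^2/D$. Then for every $Q$ with $R(Q)=R$ and every unit vector $\xi$,
\[e_Q(\xi)\geq\gamma'\quad\text{if }\xi\in V,\qquad e_Q(\xi)\leq2\gamma^p<c\quad\text{if }\xi\in V^\perp.\]
If $Q$ is good we set $V_Q=V$. A good cube has the same root as its parent, which gives the last assertion. Condition (2) of flatness follows from Lemma \ref{lem:lower} with $r=\ell(Q)$. If condition (1) fails for $x$ and $\xi$, take $\psi(y)=-\chi_{Q,\lambda}(y)\,\xi\cdot(y-x)$. Then $|\psi|\leq\lambda\ell(Q)$, while $\Lip(\xi\cdot u+\psi)$ is at most $3$ and vanishes on $Q\setminus\partial_\lambda Q$. Thus $e_Q(\xi)\leq C\lambda^\eta+\lambda^p$, which is less than $\gamma'$ for small $\lambda$.
\end{proof}

\begin{lemma}\label{lem:tree}
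Given $\lambda\in(0,1)$ and $\varepsilon>0$ there is a $K>1$ with the following property. Let $\ell(R)\leq\diam X$ and let $\mathcal T$ be a family of $(V,\lambda)$-flat subcubes of $R$, for a fixed $V$, which contains the parent of each of its members other than $R$. Then the union of those $Q\in\mathcal T$ with
\begin{equation}\label{eq:heavy}
\mu(Q)/\nu(Q)>K\mu(R)/\nu(R)
\end{equation}
has $\mu$ measure at most $\varepsilon\mu(R)$.
\end{lemma}

\begin{proof}
It suffices to estimate the union $\Omega_0$ of a finite nonempty disjoint family $\mathcal A\subset\mathcal T$ of cubes satisfying \eqref{eq:heavy}. Note that $\nu(\Omega_0)\leq\nu(R)/K$. Let $\mathcal F$ consist of $R$ and the children of all proper ancestors, up to $R$, of members of $\mathcal A$. Call a member of $\mathcal F$ a leaf if it has no children in $\mathcal F$. The leaves are disjoint, cover almost all of $R$ and include $\mathcal A$, and the other members of $\mathcal F$ lie in $\mathcal T$. Let $n=\dim V\geq1$, let $P$ be the orthogonal projection onto $V$, and let $\mathfrak m$ be the measure placing mass $\ell(T)^n$ at $z_T$ for each leaf $T$.

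We first show that
\begin{equation}\label{eq:upper}
\mathfrak m(Q)\leq C\ell(Q)^n\qquad\text{for }Q\in\mathcal F.
\end{equation}
Let $T,T'$ be distinct leaves with $\ell(T)\geq\ell(T')$ and put $s=|z_T-z_{T'}|$, so that $s>a\ell(T)$. The smallest proper ancestor $S$ of $T$ with $\ell(S)\geq s$ lies in $\mathcal T$ and has $\ell(S)\leq s/(ab)$. By flatness of $S$, the component of $z_T-z_{T'}$ in $V^\perp$ has length less than $s/2$, and so $|Pz_T-Pz_{T'}|>a\ell(T)/2$. Hence the balls in $V$ with centre $Pz_T$ and radius $a\ell(T)/4$ are disjoint. Those with $T\subset Q$ lie in a ball of radius $2\ell(Q)$, which proves \eqref{eq:upper}.

Next, let $x$ belong to a leaf $T$ and let $\ell(T)/b\leq r\leq\ell(R)$. The cube containing $x$ with $br<\ell\leq r$ lies in $\mathcal T$, so the inclusion $u$ is $(\R^n,b\lambda)$-nondegenerate at $x$ and scale $r$. Apply Theorem \ref{thm:main} with the balls $B(z_T,\ell(T)/b)$. For $Q\in\mathcal F$ and any union $F\subset Q$ of leaves we obtain
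\begin{equation}\label{eq:both}
\max\Big\{\frac{\mu(F)}{\mu(Q)},\frac{\nu(F)}{\nu(Q)}\Big\}\leq C\Big(\frac{\mathfrak m(F)}{\ell(Q)^n}\Big)^\alpha.
\end{equation}

Suppose $\Omega$ is a union of members of $\mathcal F$, $Q\in\mathcal F$ and $\nu(\Omega\cap Q)\leq\nu(Q)/2$. Using \eqref{eq:both} for $\nu$ and the leaves in $Q\setminus\Omega$, and then \eqref{eq:upper}, we see that $\mathfrak m(Q\setminus\Omega)\geq\beta\,\mathfrak m(Q)$ for a constant $\beta\in(0,1/2]$. Lemma \ref{lem:iterate} now gives $\mathfrak m(\Omega_0)\leq CK^{-\alpha'}\ell(R)^n$ for some $\alpha'>0$. Finally \eqref{eq:both} for $\mu$ gives $\mu(\Omega_0)\leq CK^{-\alpha\alpha'}\mu(R)$, and we take $K$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:subsets}]
Fix a cube $Q_0$ with $\ell(Q_0)\leq\diam X$ and apply Lemma \ref{lem:corona}. Call a good cube $R$ a top if its parent is bad, and let $\mathcal T(R)$ consist of the subcubes of $R$ joined to $R$ by a chain of good cubes. The tops satisfy $\sum\mu(R)\leq C_1\mu(Q_0)$, and Lemma \ref{lem:tree} applies to each $\mathcal T(R)$. Let $K$ correspond to $\varepsilon=1/(8C_1)$.

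Let $Z$ be the set of points of $Q_0$ that lie in at most $8C_1$ bad cubes and, for every top $R$, in no $Q\in\mathcal T(R)$ satisfying \eqref{eq:heavy}. Each requirement excludes measure at most $\mu(Q_0)/8$, so $\mu(Z)\geq3\mu(Q_0)/4$.

Follow the ratio $\mu(Q)/\nu(Q)$ down the cubes containing a point of $Z$. It grows by at most a constant factor from any cube to its child, and by at most a factor $K$ along each of the at most $8C_1$ runs of consecutive good cubes. So there is a constant $M\geq1$ such that every subcube $Q$ of $Q_0$ which meets $Z$ satisfies
\[\frac{\mu(Q)}{\mu(Q_0)}\leq M\frac{\nu(Q)}{\nu(Q_0)}.\]
If $\Omega$ is a union of subcubes of $Q_0$ with $\nu(\Omega)\leq\nu(Q_0)/(4M)$, summing over the maximal ones gives $\mu(\Omega\cap Z)\leq\mu(Q_0)/4$. Hence $\mu(\Omega)\leq\mu(Q_0)/2$. Since $Q_0$ was arbitrary, Lemma \ref{lem:iterate} and the discussion following it show that $\mu\in A_\infty(\nu)$.
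\end{proof}

For Ahlfors regular sets we can identify the class.

\begin{corollary}
Let $X\subset\R^D$ be closed and Ahlfors $s$-regular, where $s>0$. If $X$ carries any admissible measure then $s$ is an integer, $\mathcal H^s|_X$ is admissible, and the admissible measures are exactly those in $A_\infty(\mathcal H^s|_X)$.
\end{corollary}

\begin{proof}
Let $n=\lceil s\rceil$, $x\in X$ and $r\leq\diam X$. The part of $X\cap B(x,r)$ within distance $tr$ of an affine plane of dimension at most $n-1$ has measure at most $Ct^{s-n+1}r^s$. So, for a fixed small $t$, we can choose $y_1,\ldots,y_n\in X\cap B(x,r)$ with each $y_i$ at distance at least $tr$ from the affine span of $x,y_1,\ldots,y_{i-1}$. Projecting onto the span of the $y_i-x$ shows that the inclusion is $(\R^n,\lambda)$-nondegenerate at $x$ and scale $r$, for a fixed $\lambda>0$. By Corollary \ref{cor:content}, an admissible $\mu$ satisfies $\mu(F)\leq C(\mathcal H^n(F)/r^n)^\alpha\mu(B(x,r))$ for $F\subset B(x,r)$. If $s<n$ this would give $\mu=0$. So $s=n$ and $\mu\in A_\infty(\mathcal H^s|_X)$, and Lemma \ref{lem:transfer} completes the proof.
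\end{proof}

\section{Further Discussion}
The conclusion of Theorem \ref{thm:carnot} cannot be strengthened by fixing $p$. For $n\geq2$ the weights $|x|^t$, $t>-n$, are $p$-admissible for every $p>1$ \cite[Chapter 15]{HKM}. No single class $A_q$ contains all of them, and no single exponent $\alpha$ serves for all of them in \eqref{eq:Ainfty}. We have described the measures that are admissible for some exponent, and do not give a description of those admissible for a prescribed one.

The hypotheses cannot be weakened much either. The sum of Lebesgue measure and a singular doubling measure satisfies \eqref{eq:PI} with $p=\infty$. A doubling weight that is not $A_\infty$ \cite{FM} makes $\R^n$ a differentiability space, so a differentiable structure is not a substitute for the Poincar\'e inequality. Some assumption on $X$ is also needed in Theorem \ref{thm:subsets}, since Schioppa \cite{Schioppa} constructed a metric space carrying mutually singular admissible measures.

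It would be interesting to know which metric spaces carry only one $A_\infty$ class of admissible measures. Our argument follows one fixed finite collection of Lipschitz functions through all scales, and so does not apply as it stands to subsets of Hilbert space or to abstract uniformly rectifiable spaces. We also do not know whether Theorem \ref{thm:subsets} holds for arbitrary closed subsets of a Carnot group.

\begin{thebibliography}{99}

\bibitem{ACP} G. Alberti, M. Cs\"ornyei and D. Preiss, \emph{Differentiability of Lipschitz functions, structure of null sets, and other problems}, Proceedings of the International Congress of Mathematicians (Hyderabad, 2010), vol. III, 1379--1394.

\bibitem{Allard} W. K. Allard, \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. \textbf{44} (1986), 1--28.

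\bibitem{Azzam} J. Azzam, \emph{Poincar\'e inequalities and uniform rectifiability}, Rev. Mat. Iberoam. \textbf{37} (2021).

\bibitem{Bate} D. Bate, \emph{Structure of measures in Lipschitz differentiability spaces}, J. Amer. Math. Soc. \textbf{28} (2015), 421--482.

\bibitem{BO} D. Bate and T. Orponen, \emph{Quantitative absolute continuity of planar measures with two independent Alberti representations}, Calc. Var. Partial Differential Equations \textbf{59} (2020).

\bibitem{BS} D. Bate and G. Speight, \emph{Differentiability, porosity and doubling in metric measure spaces}, Proc. Amer. Math. Soc. \textbf{141} (2013), 971--985.

\bibitem{BW} D. Bate and J. Weigt, \emph{Alberti representations, rectifiability of metric spaces and higher integrability of measures satisfying a PDE}, preprint, 2025.

\bibitem{BBK} J. Bj\"orn, S. Buckley and S. Keith, \emph{Admissible measures in one dimension}, Proc. Amer. Math. Soc. \textbf{134} (2006), 703--705.

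\bibitem{Cheeger} J. Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. \textbf{9} (1999), 428--517.

\bibitem{Christ} M. Christ, \emph{A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral}, Colloq. Math. \textbf{60/61} (1990), 601--628.

\bibitem{CF} R. R. Coifman and C. Fefferman, \emph{Weighted norm inequalities for maximal functions and singular integrals}, Studia Math. \textbf{51} (1974), 241--250.

\bibitem{Coulhon} T. Coulhon, \emph{Off-diagonal heat kernel lower bounds without Poincar\'e}, J. London Math. Soc. \textbf{68} (2003), 795--816.

\bibitem{DM} G. Dal Maso and L. Modica, \emph{Nonlinear stochastic homogenization and ergodic theory}, J. Reine Angew. Math. \textbf{368} (1986), 28--42.

\bibitem{DS} G. David and S. Semmes, \emph{Analysis of and on uniformly rectifiable sets}, American Mathematical Society, 1993.

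\bibitem{DMMPR} G. De Philippis, A. Marchese, A. Merlo, A. Pinamonti and F. Rindler, \emph{On the converse of Pansu's theorem}, Arch. Ration. Mech. Anal. \textbf{249} (2025).

\bibitem{DPMR} G. De Philippis, A. Marchese and F. Rindler, \emph{On a conjecture of Cheeger}, Measure theory in non-smooth spaces, De Gruyter Open, 2017, 145--155.

\bibitem{DPR} G. De Philippis and F. Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. \textbf{184} (2016), 1017--1039.

\bibitem{FKS} E. B. Fabes, C. E. Kenig and R. P. Serapioni, \emph{The local regularity of solutions of degenerate elliptic equations}, Comm. Partial Differential Equations \textbf{7} (1982), 77--116.

\bibitem{FM} C. Fefferman and B. Muckenhoupt, \emph{Two nonequivalent conditions for weight functions}, Proc. Amer. Math. Soc. \textbf{45} (1974), 99--104.

\bibitem{FS} G. B. Folland and E. M. Stein, \emph{Hardy spaces on homogeneous groups}, Princeton University Press, 1982.

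\bibitem{Grigoryan} A. Grigor'yan, \emph{The heat equation on noncompact Riemannian manifolds}, Mat. Sb. \textbf{182} (1991), 55--87.

\bibitem{HK} P. Haj{\l}asz and P. Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. \textbf{145} (2000), no. 688.

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Oxford University Press, 1993.

\bibitem{Jerison} D. Jerison, \emph{The Poincar\'e inequality for vector fields satisfying H\"ormander's condition}, Duke Math. J. \textbf{53} (1986), 503--523.

\bibitem{Keith} S. Keith, \emph{Modulus and the Poincar\'e inequality on metric measure spaces}, Math. Z. \textbf{245} (2003), 255--292.

\bibitem{KMR} L. Korobenko, D. Maldonado and C. Rios, \emph{From Sobolev inequality to doubling}, Proc. Amer. Math. Soc. \textbf{143} (2015), 4017--4028.

\bibitem{Merlo} A. Merlo, \emph{On the WALA conjecture, Alberti representations and applications}, arXiv:2605.29804.

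\bibitem{Saloff} L. Saloff-Coste, \emph{A note on Poincar\'e, Sobolev, and Harnack inequalities}, Internat. Math. Res. Notices (1992), 27--38.

\bibitem{Schioppa} A. Schioppa, \emph{Poincar\'e inequalities for mutually singular measures}, Anal. Geom. Metr. Spaces \textbf{3} (2015), 40--45.

\bibitem{Stein} E. M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.

\end{thebibliography}

\end{document}
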